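\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\pt}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Incompleteness of moduli]{Incompleteness of the moduli of canonically polarized manifolds\\ and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli stack of canonically polarized manifolds is known to be hyperbolic. We show that in every fiber dimension $n\geq4$ it has components which are not complete hyperbolic and carry no complete Finsler metric of non-positive holomorphic curvature. Their Teichm\"uller spaces are not Stein and have no complete K\"ahler-Einstein metric.

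The reason is a smooth point of the moduli stack of stable varieties near which the singular varieties form a submanifold of codimension three. The period map extends across it as an embedding. It follows that the purity theorem for families of curves fails in these dimensions, and that smoothness of the stable limit of a degeneration cannot be read off from any kind of monodromy.
\end{abstract}
\maketitle

\section{Introduction}
The base of an effectively parameterized family of canonically polarized manifolds is negatively curved. Viehweg and Zuo \cite{vz} proved its Brody hyperbolicity. Schumacher \cite{sch1,sch2} computed the curvature of the sheaves $R^pf_*\Lambda^p\cT_{\cX/S}$ and used it to construct Finsler metrics of negative holomorphic curvature, and To and Yeung \cite{ty} proved Kobayashi hyperbolicity. Viehweg's conjecture \cite{cp} and the big Picard theorem \cite{dlsz} followed. In all these respects the moduli stack behaves like that of curves.

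For curves more is true, because the negative curvature comes with completeness. Teichm\"uller space is Stein by Bers and Ehrenpreis \cite{be}. Its Kobayashi metric is the Teichm\"uller metric by Royden \cite{ro}, hence complete. It has a complete K\"ahler-Einstein metric by Cheng, Mok and Yau \cite{cy2,my}. On the algebraic side, a smooth family of curves over a smooth base extends across any subset of codimension two, by Moret-Bailly \cite{mb}. The hyperbolicity theorems above leave open whether these statements hold in higher dimensions. In particular, they leave open whether the Finsler metrics can be chosen complete.

We prove that all four statements fail from dimension four on. The cause is local.

\begin{maintheorem}\label{mt1}
Let $n\geq4$. There are projective $n$-folds $X_0$ of arbitrarily large volume, with Gorenstein terminal singularities and ample canonical bundle, whose Kuranishi family $\cX\to(S,0)$ has the following properties.
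\begin{enumerate}
\item[(a)] The base $S$ is smooth.
\item[(b)] The set $\Sigma\subset S$ of points with singular fiber is a submanifold of codimension three through $0$.
\item[(c)] The period map of the primitive middle cohomology extends from $S\setminus\Sigma$ to an embedding of $S$ into the period domain.
\end{enumerate}
For $n=4$ the smooth fibers are simply connected and have $b_2=1$.
\end{maintheorem}

Thus the smooth fibers are unobstructed and satisfy the infinitesimal Torelli theorem. Let $\cM_0$ be the connected component of the moduli stack of canonically polarized manifolds which contains them.

\begin{maintheorem}\label{mt2}
Let $T$ be the coarse space of any connected covering of $\cM_0$, for instance the moduli space, the Teichm\"uller space, or the universal covering.
\begin{enumerate}
\item[(a)] $T$ is not holomorphically convex and has no plurisubharmonic exhaustion. In particular it is not Stein.
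\item[(b)] $T$ is neither complete hyperbolic nor taut.
\item[(c)] Every Finsler pseudo-metric of non-positive holomorphic curvature on $\cM_0$ or on $T$ is incomplete.
\item[(d)] If $T$ is the Teichm\"uller space, then $S\setminus\Sigma$ is an open subset of $T$. No smooth open subset of $T$ containing it has a complete K\"ahler metric with $-C\omega\leq\Ric(\omega)\leq0$ for some constant $C$. In particular, $T$ has no complete K\"ahler-Einstein metric.
\end{enumerate}
\end{maintheorem}

The filling-in problem asks for conditions on a smooth family over the punctured disk which guarantee a smooth central fiber after base change (cf.\ Wang \cite{wa}). For curves, finite order of the monodromy in the mapping class group is such a condition. In higher dimensions, examples of Friedman \cite{fr} and Voisin \cite{vo} show that the cohomological and the differentiable monodromy are too weak. We find that no finer notion of monodromy can help.

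\smallskip
{\bf Application.} {\it There is a family of canonically polarized fourfolds over the punctured disk whose classifying map to the moduli stack is null-homotopic, and which has no smooth K\"ahler filling after any base change.}
\smallskip

The examples come from the dual defect of the Grassmannian $Gr(2,5)$. It is classical that the hyperplane sections of a variety with small dual form a family with a discriminant of high codimension (Mumford \cite{mu}, Ein \cite{ein}). Biran and Jerby \cite{bj} studied the symplectic topology of such families. Their fibers are uniruled, so they say nothing about moduli of varieties of general type. We pass to the affine cone, where the defect becomes a property of an isolated singularity, and then make the canonical bundle ample by a double covering.

Deforming a cone by moving linear sections is Pinkham's method \cite{pi}. Buchweitz, Ebeling and von Bothmer \cite{beb} used the duality of $Gr(2,5)$ in this way for the cone over an elliptic quintic, whose discriminant is a divisor. The cone over the twisted cubic does have a small discriminant \cite{pi}, but its smoothings are not $\mathbb Q$-Gorenstein, so they do not occur in stable families. The point of our construction is that the defect survives in a Gorenstein family.

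We do not decide the dimensions $n=2,3$. The theorems also say nothing about the growth of fundamental groups, which is the subject of the topological hyperbolicity of L\"u, Sun and Zuo \cite{lsz}.

\section{Moduli stacks and Teichm\"uller spaces}

\subsection{Stable varieties and Kuranishi spaces}\label{ss:stable}
Let $\ol\cM$ be the moduli stack of stable varieties of dimension $n$, and let $\cM\subset\ol\cM$ be the open substack of canonically polarized manifolds. Their coarse spaces are denoted by $M\subset\ol M$. We use the following facts from \cite{ko}.

The stack $\ol\cM$ is a separated Deligne-Mumford stack, so $\ol M$ is Hausdorff. Let $X_0$ have Gorenstein canonical singularities and ample canonical bundle. Then every small flat deformation of $X_0$ is a stable family, and a small representative $S$ of the Kuranishi space of $X_0$ is \'etale over $\ol\cM$. In particular, the germ $(S,s)$ is the Kuranishi space of $\cX_s$ for every $s\in S$.

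The Hausdorff property gives:

\begin{lemma}\label{le:div}
Suppose that $X_0$ is singular, and let $s_k\to0$ be points of $S$ with smooth fibers. Then the sequence $[\cX_{s_k}]$ has no accumulation point in $M$.
\end{lemma}

\subsection{Coverings and metrics}\label{ss:cov}
Let $T$ be the coarse space of a connected covering of a component $\cM_0$ of $\cM$. There is a holomorphic map $T\to M$. If a family with fibers in $\cM_0$ is given over a simply connected manifold $B$, then its classifying map lifts to a holomorphic map $B\to T$.

For the {\em Teichm\"uller space} one fixes a manifold $X_*$ in $\cM_0$ and takes a component of the space of pairs consisting of a manifold $X$ in $\cM_0$ and an isotopy class of diffeomorphisms $X_*\to X$. Near such a pair, $T$ is the quotient of the Kuranishi space of $X$ by a finite group. The marking defines a global period map from $T$ to the period domain of the primitive middle cohomology.

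\begin{definition}
A {\em Finsler pseudo-metric} on a complex space or stack is an upper semi-continuous function $F\geq0$ on the Zariski tangent vectors with $F(av)=|a|F(v)$ for $a\in\C$. It has {\em non-positive holomorphic curvature} if $\log F(\phi')$ is subharmonic or identically $-\infty$ for every holomorphic map $\phi$ from a disk. It is {\em incomplete} if some path of finite length is not contained in a compact set.
\end{definition}

Hermitian metrics of non-positive holomorphic sectional curvature are included. The curvature condition is preserved by holomorphic pull-back.

We will also use the invariant hermitian metric of the period domain. Its pull-back under an immersive period map is a K\"ahler metric of non-positive holomorphic bisectional curvature. Its holomorphic sectional curvature is at most $-\kappa$, where $\kappa>0$ depends only on the domain \cite{gs,lu}.

\section{Estimates near a submanifold of codimension three}\label{se:est}
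Let $\Delta$ be the unit disk, let $N\geq3$, and put
$$
\Omega=\Delta^N\setminus\{z_1=z_2=z_3=0\}.
$$
This domain is simply connected. Let $\Omega'\subset\Omega$ be the subset where all $|z_i|\leq1/2$. The set
$$
K=\{z\in\Omega';\ \max(|z_1|,|z_2|,|z_3|)=1/2\}
$$
is compact. The next two lemmas rest on the maximum principle, like the extension theorems of Griffiths \cite{gr2} and Shiffman \cite{sh}.

\begin{lemma}\label{le:psh}
Every plurisubharmonic function $u$ on $\Omega$ satisfies $u\leq\max_Ku$ on $\Omega'$.
\end{lemma}

\begin{proof}
Let $z\in\Omega'$. Choose $i\leq3$ with $z_i\neq0$, and $j\leq3$ different from $i$. Letting $z_j$ vary in $|z_j|\leq1/2$ gives a disk in $\Omega$ through $z$ with boundary in $K$.
\end{proof}

Let $\gamma$ be the polygonal path in the $(z_1,z_2)$-plane that runs successively through
$$
(2^{-k},2^{-k}),\quad(2^{-k-1},2^{-k}),\quad(2^{-k-1},2^{-k-1}),\qquad k=1,2,\ldots
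$$
It lies in $\Omega'$, tends to $0$, and has Euclidean length one.

\begin{lemma}\label{le:path}
The path $\gamma$ has finite length for every Finsler pseudo-metric $F$ of non-positive holomorphic curvature on $\Omega$. Its corners form a Cauchy sequence for the Kobayashi distance of $\Omega$.
\end{lemma}

\begin{proof}
By upper semi-continuity, $F(\pt/\pt z_1)$ and $F(\pt/\pt z_2)$ are bounded on $K$ by a constant $C$. Each segment of $\gamma$ lies in a unit disk in $\Omega$ on which only one coordinate $z_j$ varies. The circle $|z_j|=1/2$ of this disk lies in $K$, and $\log F(\pt/\pt z_j)$ is subharmonic on the disk. Hence $F(\pt/\pt z_j)\leq C$ on the segment, and $\gamma$ has length at most $C$.

The Poincar\'e metric of the same disk bounds the Kobayashi distance between the ends of the segment by a fixed multiple of its Euclidean length.
\end{proof}

For the Ricci curvature we follow an argument of Mok and Yau \cite{my}. They obtain a lower bound for the metric from the coordinates of a bounded domain. Here it will come from the period map. Let $\omega_e$ be the Euclidean form.

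\begin{proposition}\label{pr:ric}
Let $U$ be a connected complex manifold containing $\Omega$ as an open subset, such that $\gamma$ lies in no compact subset of $U$. Let $h$ be a smooth semi-positive $(1,1)$-form on $U$. Suppose that:
\begin{enumerate}
\item[(i)] on a dense open set, $h$ is a K\"ahler metric with non-positive bisectional curvature and holomorphic sectional curvature at most $-\kappa<0$;
\item[(ii)] $h\geq\varepsilon\omega_e$ on $\Omega$ near $0$, for some $\varepsilon>0$.
\end{enumerate}
Then $U$ has no complete K\"ahler metric $\omega$ with $-C\omega\leq\Ric(\omega)\leq0$.
\end{proposition}

\begin{proof}
Let $\omega$ be such a metric and put $u=\tr_\omega h$. On the dense open set, the curvature $R$ of $h$ satisfies, in an $\omega$-unitary frame,
$$
-\sum_{i,j}R(e_i,\ol e_i,e_j,\ol e_j)\geq\kappa\sum_ih(e_i,\ol e_i)^2\geq\frac\kappa Nu^2.
$$
The Chern-Lu formula therefore gives
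$$
\tr_\omega\sqrt{-1}\pt\ol\pt u\geq-Cu+\frac\kappa Nu^2.
$$
By continuity this holds on all of $U$. On a complete manifold with Ricci curvature bounded below, every non-negative solution of this inequality is bounded \cite{cy1,ya}. With (ii) we get $\omega\geq\varepsilon'\omega_e$ on $\Omega$ near $0$.

Since $\Ric(\omega)\leq0$, the function $\log(\omega^N/\omega_e^N)$ is plurisubharmonic on $\Omega$. By Lemma~\ref{le:psh} it is bounded above on $\Omega'$. So near $0$ the eigenvalues of $\omega$ with respect to $\omega_e$ are bounded below, and their product is bounded above. Hence they are bounded above, and $\gamma$ has finite length. This contradicts completeness.
\end{proof}

\section{A stable family with small discriminant}\label{se:fam}
Let $G=Gr(2,5)\subset\PP^9$, and let $\wh G\subset\Lambda^2\C^5$ be its affine cone, with Pl\"ucker coordinates $p=(p_{ij})$. The coordinate ring $A$ of $\wh G$ is a normal Gorenstein ring of dimension seven, defined by quadrics, and $K_G=\cO(-5)$. Put
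\begin{equation}\label{eq:alpha}
\alpha_1=p_{14}+p_{23},\qquad\alpha_2=p_{15}+p_{24},\qquad\alpha_3=p_{25}+p_{34}.
\end{equation}

\begin{lemma}\label{le:subm}
The map $\alpha=(\alpha_1,\alpha_2,\alpha_3):\wh G\setminus\{0\}\to\C^3$ is a submersion. So is every triple $\alpha'$ of linear forms close to $\alpha$.
\end{lemma}

\begin{proof}
The tangent space of $\wh G$ at $v\wedge w\neq0$ is $v\wedge\C^5+w\wedge\C^5$. A linear form in $p$ is a skew form on $\C^5$. If it vanishes on this tangent space, then its kernel contains $v$ and $w$, so its rank is at most two.

The skew form $\sum\lambda_i\alpha_i$ has the Pfaffians
$$
\lambda_1^2,\qquad\lambda_3^2,\qquad\lambda_2^2-\lambda_1\lambda_3
$$
for the index sets $1234$, $2345$ and $1245$. Thus it has rank four whenever $\lambda\neq0$. Since $\PP^2$ is compact, this remains true for $\alpha'$ near $\alpha$.
\end{proof}

In particular $\alpha^{-1}(c)$ is smooth for every $c\neq0$. The fiber $\alpha^{-1}(0)$ is the cone over a smooth threefold $V\subset\PP^6$ with $K_V=\cO(-2)$, the del Pezzo threefold of degree five. Its coordinate ring
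$$
B=A/(\alpha_1,\alpha_2,\alpha_3)
$$
is a normal Gorenstein domain of dimension four. The vertex has embedding dimension seven, so it is singular. Blowing it up gives a resolution with exceptional divisor $V$, whose discrepancy is one by adjunction. So the singularity is terminal.

Fix an integer $d\geq4$ and an element $g\in A_{2d}$ which defines a smooth divisor on $V$. Let $x$ and $y$ be variables of weights $1$ and $d$, and let
$$
\ol Z=\{[p:x:y];\ p\in\wh G\}\subset\PP(1^{11},d).
$$
The open subset $Z=\{p\neq0\}$ is the total space of $\cO(1)\oplus\cO(d)$ over $G$. For a parameter
$$
t=(\ell_1,\ell_2,\ell_3,\Phi)\in A[x,y]_1^{\oplus3}\oplus A[x,y]_{2d}
$$
we let $X_t\subset\ol Z$ be the subscheme $\ell_1=\ell_2=\ell_3=\Phi=0$. We write
$$
\ell_i=\alpha_i'(p)-c_ix,\qquad c=(c_1,c_2,c_3).
$$
Let $P$ be a small ball about the parameter $t_0$ given by
\begin{equation}\label{eq:X0}
X_0=X_{t_0}:\qquad\alpha_1=\alpha_2=\alpha_3=0,\qquad y^2-x^{2d}-g(p)=0.
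\end{equation}

\begin{proposition}\label{pr:fam}
The $X_t$, $t\in P$, form a flat family of Gorenstein fourfolds with $K_{X_t}=\cO(d-3)$ and $K_{X_t}^4=10(d-3)^4$. The variety $X_0$ is terminal. The open set $X_t^\circ=X_t\cap Z$ is the smooth locus of $X_t$, and $X_t$ is singular if and only if $c=0$. The smooth fibers are simply connected with $b_2=1$.
\end{proposition}

\begin{proof}
The coefficient of $y^2$ in $\Phi$ is non-zero. So $X_t$ misses the point $[0:0:1]$, and $\cO(1)$ is an ample line bundle on $X_t$. Away from that point, $\ol Z$ is Gorenstein of dimension eight with canonical bundle $\cO(-6-d)$.

The variety $X_0$ is a double covering of the projective cone over $V$. The branch divisor $x^{2d}+g=0$ is smooth and misses the vertex. So $X_0$ has dimension four, and its singular points are $q_\pm=[0:1:\pm1]$. Near each of them $X_0$ is isomorphic to the cone over $V$. The four equations thus form regular sequences for $t$ near $t_0$. This gives flatness, and adjunction gives the canonical bundle.

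Choose a neighborhood of the points $(q_\pm,t_0)$ in the total space on which $x\neq0$ and $\pt\Phi/\pt y\neq0$. After shrinking $P$, the family is smooth outside this neighborhood, by properness. Inside it we set $x=1$ and eliminate $y$. This identifies $X_t$ locally with
$$
\{p\in\wh G;\ \alpha'(p)=c\}.
$$
By Lemma~\ref{le:subm} this space is smooth where $p\neq0$. It contains the point $p=0$ exactly when $c=0$, and that point is then singular.

Let $c\neq0$. Then $X_t$ is a double covering of the smooth linear section $Y=\{[p]\in G;\ \alpha'(p)\in\C c\}$ of dimension four. The ramification divisor is a smooth threefold which is ample both in $X_t$ and in $Y$. By the Lefschetz theorem, $X_t$ has the same $\pi_1$ and $b_2$ as $Y$, hence as $G$.
\end{proof}

\section{The boundary of the moduli stack -- Statement of the theorem and Applications}

\subsection{Statement of the theorem}
Proposition~\ref{pr:fam} concerns one particular family. The following theorem says that this family contains all deformations of $X_0$, and that the periods detect them. It is proved in Section~\ref{se:comp}.

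\begin{theorem}\label{th:kur}
Let $X_0$ be given by \eqref{eq:X0}, and let $W$ be a product of $n-4\geq0$ curves of genus two. Then the Kuranishi space $S$ of $X_0\times W$ is smooth, and the singular fibers lie over a submanifold $\Sigma$ of codimension three. The period map of the primitive cohomology of degree $n$ extends from $S\setminus\Sigma$ to $S$, and it is an immersion at $0$.
\end{theorem}

Together with Proposition~\ref{pr:fam}, and with $d\to\infty$, this gives Main Theorem~\ref{mt1}.

\subsection{Completeness and the Stein property}

\begin{proof}[Proof of Main Theorem~\ref{mt2}]
Shrink $S$ so that the period map is an embedding and $S\setminus\Sigma$ is the domain $\Omega$ of Section~\ref{se:est}. Since $\Omega$ is simply connected, the classifying map lifts to a holomorphic map $\iota:\Omega\to T$. Lemma~\ref{le:div} shows:
\begin{equation}\label{eq:div}
\text{if $z_k\in\Omega$ and $z_k\to0$, then $\iota(z_k)$ has no accumulation point in $T$.}
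\end{equation}

(a) We apply Lemma~\ref{le:psh} to $|f\circ\iota|$ for all holomorphic functions $f$ on $T$. It shows that the holomorphically convex hull of the compact set $\iota(K)$ contains $\iota(\Omega')$. By \eqref{eq:div} this hull is not compact. In the same way every plurisubharmonic function on $T$ is bounded above on $\iota(\Omega')$, so it is not an exhaustion.

(b) By Lemma~\ref{le:path}, the images of the corners of $\gamma$ form a Cauchy sequence for the Kobayashi pseudo-distance of $T$. By \eqref{eq:div} they do not converge. The disks
$$
\phi_k(\zeta)=\iota(\zeta,2^{-k},0,\ldots,0)
$$
converge at $\zeta=1/2$ and leave every compact set at $\zeta=0$. So no subsequence is convergent or compactly divergent, and $T$ is not taut.

(c) We pull the pseudo-metric back to $\Omega$. By Lemma~\ref{le:path} the image of $\gamma$ has finite length, and by Lemma~\ref{le:div} it lies in no compact set.

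(d) Let $T$ be the Teichm\"uller space. By Sections~\ref{ss:stable} and~\ref{ss:cov}, the map $\iota$ is locally the quotient by a finite group. It is injective, because its composition with the period map of $T$ is injective. Hence it is an open embedding.

Let $U\subset T$ be a smooth open subset containing $\iota(\Omega)$. We may assume it connected. Let $h$ be the pull-back to $U$ of the invariant metric of the period domain. The period map is immersive on $\iota(\Omega)$, hence outside a proper analytic subset of $U$. This gives condition (i) of Proposition~\ref{pr:ric}. Condition (ii) holds because the period map extends to an immersion at $0$. So the proposition applies. A complete Einstein metric of positive Ricci curvature is excluded by Myers' theorem, since $U$ is not compact.
\end{proof}

Parts (a), (b) and (c) do not need Theorem~\ref{th:kur}. For them one can use the family of Proposition~\ref{pr:fam} in which only $c$ varies, multiplied by $W$.

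\subsection{Purity and the filling-in problem}
Over bases of small dimension, the discriminant of a stable family is subject to no local condition at all.

\begin{corollary}\label{co:disc}
Let $n\geq4$. Let $(S',0)$ be a germ of a complex space of dimension at most three, and let $D\ni0$ be a closed analytic subset. Then there is a stable family of $n$-folds over $(S',0)$ whose singular fibers lie exactly over $D$.
\end{corollary}

\begin{proof}
Let $I$ be the ideal of $D$. Choose $c_1,c_2,c_3\in I$ successively, with $c_i$ outside all those minimal primes of $(c_1,\ldots,c_{i-1})$ which do not contain $I$. A prime that contains $c_1,c_2,c_3$ but not $I$ would have height at least three. It would then be the maximal ideal, which does contain $I$. So $D$ is the zero set of $c=(c_1,c_2,c_3)$.

Now take the family $\alpha_i=c_ix$, $y^2=x^{2d}+g$ of Proposition~\ref{pr:fam}, multiplied by $W$.
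\end{proof}

For $S'=\C^2$ and $D=\{0\}$ we get a smooth family of canonically polarized manifolds over a punctured ball. It has no extension to such a family over the ball, since $\ol M$ is Hausdorff. So the analogue of the theorem of \cite{mb} is false for $n\geq4$.

\begin{proof}[Proof of the Application]
Let $n=4$, and take a disk in $S$ which meets $\Sigma$ only at its center $0$. The classifying map of the punctured disk factors through the simply connected space $\Omega$, so it is null-homotopic.

Suppose that after a base change the family extends to a proper submersion with a K\"ahler central fiber $X'$. Then $b_2(X')=1$. By the stability theorem of Kodaira and Spencer, a K\"ahler form on $X'$ extends continuously to K\"ahler forms on the nearby fibers. On these its class is a positive multiple of $c_1(K)$. So the same holds on $X'$, and $K_{X'}$ is ample. Thus $[X']\in M$ is a limit of the nearby fibers, which contradicts Lemma~\ref{le:div}.
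\end{proof}

For this degeneration every local system on $\cM_0$ has trivial monodromy. The fibers, with their K\"ahler-Einstein forms, even form a trivial symplectic fiber bundle over the punctured disk.

\section{Computation of the Kuranishi space and of the period map}\label{se:comp}
We describe the tangent cohomology of the smooth locus $X_t^\circ$ by a Jacobian module, in the manner of Griffiths' theory of hypersurfaces. The description holds for singular and smooth fibers alike, which lets us pass to the limit $t\to t_0$. Sheaf cohomology of non-compact varieties is algebraic throughout. Until Section~\ref{ss:prod} we have $n=4$.

\subsection{Setup}

\begin{lemma}\label{le:bott}
Let $E$ be $\cO_G$ or $\cT_G$. Then $H^i(G,E(j))=0$ for $1\leq i\leq4$ and all $j$, and $H^0(G,E(j))=0$ for $j<0$.
\end{lemma}

\begin{proof}
For $\cO_G$ this is standard. For $\cT_G(j)$ we use Bott's theorem \cite{bo}. The weight is $(j+1,j,0,0,-1)$. Adding $(4,3,2,1,0)$ gives
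$$
(j+5,\ j+3,\ 2,\ 1,\ -1).
$$
Two entries coincide for $j=-1,-2,-3,-4,-6$, and then all cohomology vanishes. The number of inversions is $0$ for $j\geq0$, it is $5$ for $j=-5$, and it is $6$ for $j\leq-7$.
\end{proof}

\begin{lemma}\label{le:res}
Let $E$ be $\cO_Z$ or $\cT_Z$, let $t\in P$ and $j\in\mathbb Z$. Then $H^1(X_t^\circ,E(j))=0$. The restriction map
$$
H^0(Z,E(j))\to H^0(X_t^\circ,E(j))
$$
is a surjection of finite-dimensional spaces, and the dimension of its target does not depend on $t$. Moreover
$$
R_t:=\bigoplus_jH^0(X_t^\circ,\cO(j))=A[x,y]/(\ell_1,\ell_2,\ell_3,\Phi).
$$
\end{lemma}

\begin{proof}
Let $Z_1$ be the total space of $\cO(1)$ over $G$, and let $Y_t^\circ\subset Z_1$ be given by $\ell_1=\ell_2=\ell_3=0$. It is smooth of codimension three by Lemma~\ref{le:subm}. Let $E'$ denote $\cO_G$ or $\cT_G$, or a pull-back of one of them. We have
$$
H^i(Z_1,E'(j))=\bigoplus_{a\geq0}H^i(G,E'(j-a)).
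$$
By Lemma~\ref{le:bott} this vanishes for $1\leq i\leq4$ and is finite-dimensional for $i=0$. Hence the Koszul complex
$$
0\to E'(j-3)\to E'(j-2)^{\oplus3}\to E'(j-1)^{\oplus3}\to E'(j)\to E'(j)|Y_t^\circ\to0
$$
stays exact on global sections, and $H^1(Y_t^\circ,E'(j))=0$. In particular $h^0(Y_t^\circ,E'(j))$ does not depend on $t$.

The projection $X_t^\circ\to Y_t^\circ$ is finite, and the direct image of the structure sheaf is $\cO\oplus\cO(-d)\,y$. This gives all assertions for the pull-backs of $\cO_G$ and $\cT_G$. For $\cT_Z$ they follow from the sequence
$$
0\to\cO(1)\oplus\cO(d)\to\cT_Z\to\pi^*\cT_G\to0
$$
of the projection $\pi:Z\to G$. Indeed, $H^1(\cO(j))$ vanishes both on $Z$ and on $X_t^\circ$, so all twists of this sequence are exact on global sections over both spaces.
\end{proof}

The normal bundle of $X_t^\circ$ in $Z$ is $\cN=\cO(1)^{\oplus3}\oplus\cO(2d)$. By Lemma~\ref{le:res} the normal sequence gives an exact sequence
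\begin{multline}\label{eq:normal}
0\to H^0(\cT_{X_t^\circ}(j))\to H^0(X_t^\circ,\cT_Z(j))\\
\to H^0(X_t^\circ,\cN(j))\to H^1(\cT_{X_t^\circ}(j))\to0.
\end{multline}

The variety $Z$ is the quotient of $(\wh G\setminus\{0\})\times\C^2$ by $\C^*$. By the Euler sequence and the vanishing of $H^1(Z,\cO(j))$, every section of $\cT_Z(j)$ lifts to a vector field of degree $j$ on this product. By normality, such a field is a derivation of $A[x,y]$. So \eqref{eq:normal} gives an isomorphism of graded $R_t$-modules
\begin{equation}\label{eq:Q}
Q_t:=\bigoplus_jH^1(\cT_{X_t^\circ}(j))=\frac{R_t(1)^{\oplus3}\oplus R_t(2d)}{\{(D\ell_1,D\ell_2,D\ell_3,D\Phi)\}},
\end{equation}
where $D$ runs through the derivations of $A[x,y]$. We write $Q_{t,j}$ and $R_{t,j}$ for the parts of degree $j$. Up to sign, the Kodaira-Spencer map of the family $X_t^\circ$ is the natural surjection
\begin{equation}\label{eq:ks}
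\rho_t:T_tP=A[x,y]_1^{\oplus3}\oplus A[x,y]_{2d}\to Q_{t,0}.
\end{equation}

\subsection{The Kuranishi space}

\begin{proposition}\label{pr:kur}
The Kuranishi space $S$ of $X_0$ is smooth with tangent space $Q_{t_0,0}$. The classifying map $P\to S$ is a submersion, and $\Sigma$ is a submanifold of codimension three.
\end{proposition}

\begin{proof}
The variety $X_0$ is normal, and $X_0\setminus X_0^\circ$ is finite. So the structure sheaf of a first order deformation of $X_0$ is the direct image of its restriction to $X_0^\circ$. Hence the restriction map
$$
T_0S\to H^1(\cT_{X_0^\circ})=Q_{t_0,0}
$$
is injective. Its composition with $T_{t_0}P\to T_0S$ is the surjection \eqref{eq:ks}. Thus $T_0S=Q_{t_0,0}$, and $T_{t_0}P\to T_0S$ is surjective.

Embed the germ $S$ into its Zariski tangent space. The composite map from $P$ to this vector space is a submersion with image in $S$. So $S$ is smooth, and $P\to S$ is a submersion. By Proposition~\ref{pr:fam}, the preimage of $\Sigma$ is the submanifold $c=0$. Therefore $\Sigma$ is smooth of codimension three.
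\end{proof}

\subsection{The period map}
Since $K_{X_t}=\cO(d-3)$, we have
$$
R_{t,d-3}=H^0(\Omega^4_{X_t^\circ}),\qquad Q_{t,d-3}=H^1(\Omega^3_{X_t^\circ}).
$$

\begin{lemma}\label{le:bundle}
We have $H^0(\cT_{X_0^\circ}(d-3))=0$. The spaces $R_{t,d-3}$ and $Q_{t,d-3}$ form holomorphic vector bundles on $P$ near $t_0$.
\end{lemma}

\begin{proof}
A section of $\cT_{X_0^\circ}(d-3)$ is a $3$-form on the smooth locus of $X_0$. Such forms extend to a resolution $\widetilde X$, because $X_0$ is log terminal \cite{gkkp}. The singularities are rational, so
$$
h^0(\widetilde X,\Omega^3)=h^3(\widetilde X,\cO)=h^3(X_0,\cO).
$$
The last number is zero, since $R_{t_0}$ is Cohen-Macaulay of dimension five.

The spaces $R_{t,d-3}$ and $Q_{t,d-3}$ are cokernels of linear maps between fixed finite-dimensional spaces, and these maps depend holomorphically on $t$. So their dimensions are upper semi-continuous, and it suffices to show that they are constant. For $R_{t,d-3}$ this is Lemma~\ref{le:res}. By that lemma and \eqref{eq:normal}, the dimension of $Q_{t,d-3}$ is a constant plus $h^0(\cT_{X_t^\circ}(d-3))$. It therefore has a minimum at $t_0$, and so it is constant near $t_0$.
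\end{proof}

The next lemma is the reason for the special form of equation \eqref{eq:X0}.

\begin{lemma}\label{le:mac}
If $a\in Q_{t_0,0}$ and $ra=0$ for all $r\in R_{t_0,d-3}$, then $a=0$.
\end{lemma}

\begin{proof}
The ring $R=R_{t_0}$ is free over $B[x]$ with basis $1,y$, and $y^2=x^{2d}+g$. The derivations of $A[x,y]$ are generated by $\pt/\pt x$, $\pt/\pt y$ and the derivations $\xi$ of $A$. Consider the graded $B$-module
$$
L=\frac{B(1)^{\oplus3}\oplus B(2d)}{\{(\xi\alpha_1,\xi\alpha_2,\xi\alpha_3,-\xi g)\}}.
$$
Let $e\in L_{-2d}$ be the class of $(0,0,0,1)$, and put $L'=L/Be$. The module $L'$ vanishes in degrees below $-1$. By Lemma~\ref{le:bott} and the Euler sequence, $A$ has no derivations of negative degree. Hence
\begin{equation}\label{eq:low}
L_k=B_{2d+k}\,e\cong B_{2d+k}\qquad\text{for }k\leq-2.
\end{equation}
Taking for $\xi$ the Euler derivation shows that $ge=0$.

By \eqref{eq:Q}, the module $Q_{t_0}$ is the quotient of $L\otimes_BR$ by the $R$-submodule generated by $x^{2d-1}e$ and $ye$. Since $y^2e=x^{2d}e$, these two elements generate that submodule already over $B[x]$. Therefore
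$$
Q_{t_0}=\bigoplus_{i=0}^{2d-2}L\,x^i\ \oplus\bigoplus_{i\geq2d-1}L'x^i\ \oplus\ \bigoplus_{i\geq0}L'x^iy.
$$
The last two sums vanish in degree zero. So
$$
a=\sum_{i=0}^{2d-2}a_ix^i,\qquad a_i\in L_{-i}.
$$

From $x^{d-3}a=0$ we get $a_i=0$ for $i\leq d+1$. Now let $i\geq d+2$, and choose $0\neq b\in B_{d-3}$. From $ba=0$ we get $ba_i=0$ in $L_{d-3-i}$. Both $a_i$ and $ba_i$ lie in the range of \eqref{eq:low}, and $B$ is a domain. So $a_i=0$ also in this case.
\end{proof}

\begin{proposition}\label{pr:per}
The period map extends from $S\setminus\Sigma$ to $S$. For $0\neq v\in T_0S$, the component $F^4\to F^3/F^4$ of its derivative in the direction $v$ is non-zero.
\end{proposition}

\begin{proof}
The monodromy on $S\setminus\Sigma$ is trivial, and $\Sigma$ is contained in a smooth divisor. A period map with trivial monodromy extends holomorphically across a smooth divisor, with values in the period domain \cite[Theorem~9.5]{gr1}. This gives the extension.

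We pull the extended Hodge bundles back to $P$. Since $b_2=1$, the spaces $H^{4,0}$ and $H^{3,1}$ of a smooth fiber are primitive. So over $c\neq0$ we have isomorphisms of holomorphic vector bundles
$$
F^4_t\cong R_{t,d-3},\qquad F^3_t/F^4_t\cong Q_{t,d-3}.
$$
By Lemma~\ref{le:bundle} both sides are vector bundles on all of $P$. By Hartogs' theorem the isomorphisms and their inverses extend across $c=0$.

Over $c\neq0$, the derivative of the period map in a direction $w$ is the cup product with the Kodaira-Spencer class. Up to sign it is thus $r\mapsto r\rho_t(w)$. By continuity this also holds at $t_0$. The claim now follows from Proposition~\ref{pr:kur} and Lemma~\ref{le:mac}.
\end{proof}

\subsection{Higher dimensions}\label{ss:prod}

\begin{proof}[Proof of Theorem~\ref{th:kur}]
For $n=4$ the theorem consists of Propositions~\ref{pr:kur} and~\ref{pr:per}. Write $S_4$ and $\Sigma_4$ for the spaces obtained there.

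Let $W=C_1\times\ldots\times C_{n-4}$. We have $H^0(\cT_{C_i})=0$ and $H^0(\cO_{X_0^\circ})=\C$. Also $H^0(\cT_{X_0^\circ})=0$ by Lemma~\ref{le:bundle}. The K\"unneth formula gives
$$
H^1(\cT_{X_0^\circ\times W})=H^1(\cT_{X_0^\circ})\oplus\bigoplus_iH^1(\cT_{C_i}).
$$
As in Proposition~\ref{pr:kur}, the first order deformations of $X_0\times W$ inject into this space. Let $S_W$ be the product of the Kuranishi spaces of the curves. The product family over the manifold $S_4\times S_W$ then has a bijective Kodaira-Spencer map, so it is the Kuranishi family. Its singular fibers lie over $\Sigma_4\times S_W$.

The period map extends as in Proposition~\ref{pr:per}. The K\"unneth decomposition of the Hodge structures persists over $\Sigma_4\times S_W$, and
$$
F^n=F^4\otimes\bigotimes_iH^0(K_{C_i}).
$$
The derivatives of $F^n$ in the directions of $S_4$ and of the individual curves have values in different K\"unneth summands. The first is non-zero in every non-zero direction, by Proposition~\ref{pr:per}. So are the others, because for a curve of genus two the map $S^2H^0(K)\to H^0(K^{\otimes2})$ is surjective. Hence the period map is an immersion at $0$.
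\end{proof}

\end{document}
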